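\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{problem}{Open Problem}[section]
\numberwithin{equation}{section}

\newcommand{\Ao}{\mathring{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Critical integral pinching and mean curvature flow]{The convergence of mean curvature flow under critical integral pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10, 53C40}
\keywords{Mean curvature flow, submanifold, convergence theorem, integral curvature, differentiable sphere theorem}

\begin{abstract}
We prove that the mean curvature flow of a closed $n$-dimensional submanifold of a Euclidean space or a sphere, of any codimension, converges to a round point or a totally geodesic sphere if $\|\Ao\|_n\le n^{-1/2}$. This solves two problems of Liu, Xu, Ye and Zhao for all $n\ge2$. We also find the asymptotically optimal condition: convergence holds if $\int|\Ao|^n\le(1-C_0/n)Vol(S^n)$, with $C_0$ an absolute constant, while neckpinches occur with $\int|\Ao|^n\le(1+o(1))Vol(S^n)$.
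\end{abstract}

\maketitle

\section{Introduction}

Let $\F^{n+d}(c)$ be the complete simply connected space form of curvature $c$, and let $F_0:M^n\to\F^{n+d}(c)$ be a smooth immersion of a closed connected manifold, with $n\ge2$ and $d\ge1$. The mean curvature flow starting from $F_0$ is the solution of
\[
\frac{\partial}{\partial t}F(x,t)=H(x,t),\qquad F(x,0)=F_0(x),
\]
on its maximal interval $[0,T)$. Here $H$ is the mean curvature vector of $M_t=F(M,t)$. We write $A$ for the second fundamental form, $\Ao=A-\frac1ng\otimes H$ for its tracefree part, and $\sigma_n$ for the volume of the unit $n$-sphere. We say that the flow \emph{has a spherical limit} if one of the following holds.
\begin{itemize}
\item[a)] $T<\infty$ and $M_t$ converges to a round point: it shrinks to a point, and after rescaling it converges smoothly to a round $n$-sphere.
\item[b)] $c>0$, $T=\infty$, and $M_t$ converges smoothly to a totally geodesic sphere.
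\end{itemize}

Huisken \cite{H1,H3} obtained spherical limits for convex hypersurfaces of $\R^{n+1}$ and for pinched hypersurfaces of spheres. In higher codimension this was done by Andrews--Baker \cite{AB} and Baker \cite{Ba}. For later results under pointwise conditions see \cite{LX,Chow,NV}.

Integral conditions in arbitrary codimension were studied by Liu--Xu--Ye--Zhao \cite{LXYZ}. For $n\geq3$ and $c=0$, they proved convergence to a round point when $\|\Ao\|_p$ is small. Their constant depends on $n$, $p$, $Vol(M)$ and $\|A\|_{n+2}$ if $p>1$, and $\|A\|_{n+2}$ can be replaced by $\|H\|_{n+2}$ if $p>n$. Liu--Xu--Zhao \cite{LXZ} proved similar theorems in spheres, with $\|A\|_p$ controlled for some $p>n$. Related work concerns hypersurfaces with small $\|\Ao\|_2$ \cite{LS}, the Willmore energy along the flow \cite{CW}, and flows with bounded $\|A\|_n$ \cite{HW}.

The only scale invariant norm in this family is $\|\Ao\|_n$, and it is even conformally invariant. Shiohama--Xu \cite{SX} showed that $M$ is homeomorphic to a sphere if $\|\Ao\|_n$ is below a constant depending only on $n$. Open Problems 5.2 and 5.3 of \cite{LXYZ} (arXiv version) ask whether such a condition forces a spherical limit, for $c=0$ and $c>0$ respectively. We answer both.

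\begin{theorem}\label{A}
Let $F_0:M^n\to\F^{n+d}(c)$ $(n\ge2,\ c\ge0)$ be a closed submanifold. If
\[
\|\Ao\|_n\le\frac1{\sqrt n},
\]
then $\|\Ao\|_n$ is nonincreasing along the mean curvature flow, and the flow has a spherical limit.
\end{theorem}

H\"older's inequality bounds $\|\Ao\|_n$ in terms of $\|\Ao\|_p$ and $Vol(M)$ if $p\geq n$, and in terms of $\|\Ao\|_p$ and $\|A\|_{n+2}$ if $p<n$. Hence Theorem \ref{A} contains both convergence theorems of \cite{LXYZ} quoted above, with fewer dependences in the constants.

The next two theorems determine the best constant asymptotically.

\begin{theorem}\label{B}
There is an absolute constant $C_0$ with the following property. If $F_0:M^n\to\F^{n+d}(c)$ $(n\geq2,\ c\ge0)$ is a closed submanifold with
\[
\int_M|\Ao|^nd\mu\le\Big(1-\frac{C_0}n\Big)\sigma_n,
\]
then the mean curvature flow has a spherical limit.
\end{theorem}

\begin{theorem}\label{C}
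For every $\varepsilon>0$ there is $n_0$ such that, for all $n\ge n_0$ and $c\ge0$, some embedded $n$-sphere in $\F^{n+1}(c)$ satisfies
\[
\int_M|\Ao|^nd\mu\le(1+\varepsilon)\sigma_n
\]
and its mean curvature flow becomes singular in finite time without shrinking to a point.
\end{theorem}

Let $\mathcal E(n,d,c)$ be the infimum of $\int_M|\Ao|^n$ over all closed submanifolds of $\F^{n+d}(c)$ whose flow has no spherical limit. Theorems \ref{B} and \ref{C} give
\[
\lim_{n\to\infty}\frac{\mathcal E(n,d,c)}{\sigma_n}=1,\qquad\text{uniformly in }d\geq1\text{ and }c\ge0.
\]
In particular, the optimal bound for $\|\Ao\|_n$ is asymptotic to $\sqrt{2\pi e/n}$. We do not determine it for a fixed $n$. The restriction $c\ge0$ is necessary: in hyperbolic space no positive bound suffices (Proposition \ref{hyp}).

Since hyperbolic space is conformal to a Euclidean ball, we nevertheless obtain a differentiable sphere theorem for every $c$. It proves Conjecture 1.4 of \cite{LXZ}.

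\begin{coro}
Let $M^n$ $(n\ge2)$ be a closed submanifold of $\F^{n+d}(c)$, $c\in\R$. If $\|\Ao\|_n\le n^{-1/2}$, or if $\int_M|\Ao|^n\le(1-C_0/n)\sigma_n$, then $M$ is diffeomorphic to the standard $n$-sphere.
\end{coro}

The proof of Theorem \ref{A} follows the small energy scheme of Kuwert--Sch\"atzle \cite{KS} for the Willmore flow, and uses Simons' identity in integral form as in \cite{H1}. Theorem \ref{B} needs two more ingredients. One is a Sobolev inequality with equality on the round sphere, which we prove by adapting Brendle's argument for the logarithmic Sobolev inequality \cite{Br}. The other is a monotone integral with explicit time dependence, which plays the role of the varying exponent in Gross's hypercontractivity argument \cite{G}.

Section 2 collects the formulas and known theorems that we use. In Section 3 we give a space-time integral criterion for a spherical limit. Theorems \ref{A} and \ref{B} are proved in Section 4, and the examples are constructed in Section 5. Section 6 lists some remaining questions.

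\section{Preliminaries}

In Sections 2--4 we assume $c\ge0$. Put
\[
a=|\Ao|,\qquad h=\frac Hn,\qquad k=\sqrt{|h|^2+c},\qquad \Box=\frac\partial{\partial t}-\Delta .
\]
If $c>0$, then $nk$ is the length of the mean curvature vector of $M$ in $\R^{n+d+1}\supset\F^{n+d}(c)$. At each point choose an orthonormal normal frame $\{e_\alpha\}$ with $h=|h|e_{n+1}$, and set
\[
a_1=|\Ao^{n+1}|,\qquad a_2^2=a^2-a_1^2,\qquad
N=\sum_{\alpha,\beta}\Big(\langle\Ao^\alpha,\Ao^\beta\rangle^2+\big|[\Ao^\alpha,\Ao^\beta]\big|^2\Big).
\]
The inequalities of Li--Li \cite{LL} and Andrews--Baker \cite{AB} state that
\begin{equation}\label{N}
N\le\tfrac32a^4,\qquad N\le a_1^4+4a_1^2a_2^2+\tfrac32a_2^4\le a^2(a_1^2+3a_2^2).
\end{equation}
The Codazzi equation gives $|\nabla A|^2\ge\frac3{n+2}|\nabla H|^2$ (see \cite{AB}), and so
\begin{equation}\label{cod}
|\nabla H|^2\le\frac{n(n+2)}{2(n-1)}|\nabla\Ao|^2,\qquad \operatorname{div}\Ao=\frac{n-1}n\nabla H .
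\end{equation}
In our notation, Simons' identity is
\[
\tfrac12\Delta a^2=|\nabla\Ao|^2+\langle\Ao,\nabla^2H\rangle+nk^2a^2+n|h|\sum_\alpha\tr(\Ao^{n+1}\Ao^\alpha\Ao^\alpha)-N .
\]
It implies
\begin{equation}\label{simons}
\tfrac12\Delta a^2\ge|\nabla\Ao|^2+\langle\Ao,\nabla^2H\rangle+nk^2a^2-nka^3-\tfrac32a^4 .
\end{equation}

\begin{lemma}[\cite{AB,Ba}]\label{evo}
Along the mean curvature flow, $\partial_td\mu_t=-n^2|h|^2d\mu_t$ and
\begin{align*}
\Box a^2&=-2|\nabla\Ao|^2+2\big(N+n|h|^2a_1^2-nca^2\big),\\
\Box k^2&=-2|\nabla h|^2+2|h|^2\big(nk^2+a_1^2\big).
\end{align*}
\end{lemma}

Let $\theta_n=\frac n{n-1}$ for $n\ge4$ and $\theta_2=\theta_3=\frac23$. The following is a special case of the convergence theorems of Andrews--Baker and Baker.

\begin{theorem}[\cite{AB,Ba}]\label{ABB}
If $a^2<\theta_nk^2$ everywhere on $M_t$ for some $t$, then the flow has a spherical limit.
\end{theorem}

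\begin{theorem}[Ni--Wu {\cite[Theorem 3.1]{NW}}]\label{NW}
A complete Riemannian manifold of dimension at least $3$ is compact if its curvature operator $\mathcal R$ is bounded and satisfies $\mathcal R\ge\delta\,\mathrm{Scal}\cdot\mathrm{Id}>0$ for some $\delta>0$.
\end{theorem}

\section{The mean curvature flow at the maximal time}

The next theorem shows that, under an integral condition, a round point is the only obstruction to extending the flow.

\begin{theorem}\label{crit}
Suppose that $\theta=0$, or that $n\ge4$ and $0<\theta<\theta_n$. If
\begin{equation}\label{fin}
\int_0^T\!\!\int_{M_t}(a^2-\theta k^2)_+^{\frac{n+2}2}d\mu_t\,dt<\infty,
\end{equation}
then the flow has a spherical limit.
\end{theorem}

\begin{proof}
Suppose first that $|A|$ is bounded. Then $T=\infty$, so $c>0$, and all derivatives of $A$ are bounded. Thus $(a^2-\theta k^2)_+$ is uniformly Lipschitz in space and time, and intrinsic balls of a fixed small radius have volume bounded below. By \eqref{fin}, $\max_{M_t}(a^2-\theta k^2)_+\to0$. Since $k^2\ge c>0$, Theorem \ref{ABB} applies for large $t$.

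Now suppose that $|A|$ is unbounded. Choose $(x_i,t_i)$ with $t_i\to T$ and
\[
Q_i=|A|(x_i,t_i)=\max_{M\times[0,t_i]}|A|\to\infty,
\]
and rescale the flow parabolically by $Q_i$ about $(x_i,t_i)$. By the compactness theorem for flows with bounded second fundamental form \cite{CH,Ba}, a subsequence converges smoothly on compact sets to a complete connected flow $\Sigma_t$, $t\le0$, in $\R^{n+d}$. It satisfies $|A|\le1$, with equality at a point of $\Sigma_0$. The integral in \eqref{fin} is scale invariant and its tails tend to zero, so $a^2\le\theta|h|^2$ on the limit.

We claim that $\Sigma_0$ is compact and has $h\ne0$ everywhere. If $\theta=0$, it is umbilic and not flat, hence a round sphere. Otherwise $n\ge4$, and we put
\[
f=\theta_n|h|^2-a^2\ge(\theta_n-\theta)|h|^2 .
\]
By \eqref{cod}, $\theta_n|\nabla h|^2\le|\nabla\Ao|^2$. Lemma \ref{evo} then gives $\Box f\ge-C|A|^4\ge-C'f$. By the strong maximum principle $f>0$ on $\Sigma_0$.

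By the Gauss equation, $\mathcal R=\sum_\alpha\Lambda^2A^\alpha$. The eigenvalues of $\Lambda^2A^\alpha$ are the products $\lambda_i\lambda_j$, $i<j$, of eigenvalues of $A^\alpha$. The Cauchy--Schwarz inequality gives $(\tr A^\alpha)^2\le(n-1)(|A^\alpha|^2+2\lambda_i\lambda_j)$. Summing over $\alpha$, we obtain
\[
2\mathcal R\ge\Big(\frac{|H|^2}{n-1}-|A|^2\Big)\mathrm{Id}=f\cdot\mathrm{Id}.
\]
As $\mathrm{Scal}\le n^2|h|^2$, Theorem \ref{NW} proves the claim.

Since $M$ is connected and $\Sigma_0$ is compact, the rescalings of $M_{t_i}$ converge to $\Sigma_0$ globally. Hence $a^2<\theta_nk^2$ on $M_{t_i}$ for large $i$, and Theorem \ref{ABB} applies.
\end{proof}

\section{The convergence of mean curvature flow}

We need two Sobolev inequalities whose constants do not depend on the codimension. In the second, equality holds for $\psi=k$ on a round sphere.

\begin{lemma}\label{sob}
Let $M^n$ be a closed submanifold of $\F^{n+d}(c)$. Let $\psi\ge0$, $\psi\not\equiv0$, be such that $\psi^{n/2}$ is Lipschitz, and put
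\[
E=\int_M\psi^n,\qquad G=\Big(1+\frac1n\Big)^2\int_M\psi^{n-2}|\nabla\psi|^2 .
\]
Then
\begin{equation}\label{sob1}
\frac{2\pi e}n\int_M\psi^{n+2}\le E^{\frac2n}\Big(G+\int_Mk^2\psi^n\Big).
\end{equation}
Moreover, there is a number $\ell=\ell(n)$ with $n\le\ell^2\le n+1$ such that
\begin{equation}\label{sob2}
\int_M\psi^n\Big[\psi^2-k^2+\frac2{\ell^2}\psi^2\log\frac{\sigma_n}E-\frac4{\ell^2}(\psi^2-k^2)_+\Big]\le G .
\end{equation}
\end{lemma}

\begin{proof}
We regard $M$ as a submanifold of a Euclidean space, with position vector $F$, second fundamental form $\bar A$ and $|\tr\bar A|=nk$. Approximating $\psi^{n/2}$ uniformly and in $W^{1,2}$, we may assume that $\psi$ is smooth and positive. Let $\gamma$ be the standard Gaussian measure on $\R$, and set
\[
J(s,r)=\int_\R(s+rz)_+^n\,d\gamma(z),\qquad s\in\R,\ r\ge0 .
\]

\textbf{Step 1.} For every $f\in C^2(M)$ we have
\begin{equation}\label{abp}
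1\le(2\pi)^{-\frac n2}\int_Me^{-|\nabla f|^2/2}J\Big(\frac{\Delta f}n,k\Big).
\end{equation}
Indeed, let $\xi$ be an ambient vector and $x$ a minimum point of $f-\langle F,\xi\rangle$. Then $\xi=\nabla f(x)+y$ with $y$ normal, and $\nabla^2f-\langle\bar A,y\rangle\ge0$. The map $(x,y)\mapsto\nabla f(x)+y$ on the normal bundle has Jacobian $\det(\nabla^2f-\langle\bar A,y\rangle)$. Where this matrix is nonnegative, the Jacobian is at most $n^{-n}(\Delta f-\langle\tr\bar A,y\rangle)_+^n$. Applying the area formula to the ambient standard Gaussian measure and integrating in $y$ gives \eqref{abp}.

\textbf{Step 2.} Suppose that a number $\ell>0$ and a Lipschitz function $\Gamma$ satisfy
\begin{equation}\label{maj}
J(s,r)\le(2\pi)^{\frac n2}e^{\ell s+\Gamma(r^2)}\qquad\text{for all }s,r .
\end{equation}
We claim that
\begin{equation}\label{gen}
-\int_M\psi^{n+2}\Big(\log E+\Gamma\Big(\frac{k^2}{\psi^2}\Big)\Big)\le\frac{\ell^2}2G .
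\end{equation}
Put $w=\psi^{n+1}$ and define $\beta$ by
\[
\frac{\ell\beta}\psi=-\log E-\Gamma\Big(\frac{k^2}{\psi^2}\Big)-\frac{\ell^2|\nabla\log w|^2}{2n^2\psi^2}.
\]
Then \eqref{gen} says that $\bar\beta:=\int w\beta/\int w\le0$. Suppose that $\bar\beta>0$, and let $f\in C^2(M)$ solve $\operatorname{div}(w\nabla f)=nw(\beta-\bar\beta)$. Then $\Delta f/n<\beta+|\nabla\log w||\nabla f|/n$. By \eqref{maj} and the homogeneity of $J$, the integrand of \eqref{abp} is strictly less than
\[
(2\pi)^{\frac n2}\psi^n\exp\Big(\frac{\ell\beta}\psi+\frac{\ell|\nabla\log w||\nabla f|}{n\psi}-\frac{|\nabla f|^2}2+\Gamma\Big(\frac{k^2}{\psi^2}\Big)\Big)\le(2\pi)^{\frac n2}\frac{\psi^n}E .
\]
This contradicts \eqref{abp}.

\textbf{Step 3.} Put $g(z)=z_+^ne^{-\ell z}$ and $S(r)=\sup_b\int g(b+rz)\,d\gamma(z)$. Completing the square gives
\begin{equation}\label{tilt}
\sup_se^{-\ell s}J(s,r)=e^{\ell^2r^2/2}S(r).
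\end{equation}
First take $\ell=\sqrt n$. Then $S\le\max g=n^{n/2}e^{-n}$, so \eqref{maj} holds with $\Gamma(r^2)=\frac n2(\log\frac n{2\pi e}+r^2-1)$. Inequality \eqref{sob1} is homogeneous in $\psi$, and under the normalization $E=(2\pi e/n)^{n/2}$ it is exactly \eqref{gen}.

Next let $m_j=\int z_+^jd\gamma$ and take $\ell=m_{n+1}/m_n$. We have $m_{j+1}=jm_{j-1}$ and $m_n=(2\pi)^{n/2}/\sigma_n$. The Cauchy--Schwarz inequality gives $n\le\ell^2\le n+1$. The function $J(\cdot,1)$ is log-concave, being a convolution of log-concave functions, and its logarithmic derivative at $0$ is $nm_{n-1}/m_n=\ell$. So \eqref{tilt} yields $e^{\ell^2/2}S(1)=m_n$.

The function $S$ is nonincreasing, by the semigroup property of Gaussians. Comparing densities gives $S(r)\le S(1)/r$ for $0<r\le1$. The maximum of $g$ is attained at $z_0=n/\ell$, and $(\log g)''\ge-\ell^2/n\ge-2$ on $[z_0,\infty)$. Hence
\[
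S(1)\ge g(z_0)\int_0^\infty e^{-z^2}d\gamma(z)\ge\tfrac14S(0).
\]
For $r\le1$ we conclude that $\log(S(r)/S(1))\le\min\{\log\frac1r,\log4\}\le2(1-r^2)$. Therefore \eqref{maj} holds with
\[
\Gamma(r^2)=-\log\sigma_n+\frac{\ell^2}2(r^2-1)+2(1-r^2)_+,
\]
and \eqref{gen} becomes \eqref{sob2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put
\[
I=\int_{M_t}a^{n+2},\qquad D=\int_{M_t}a^{n-2}\big(|\nabla\Ao|^2+(n-2)|\nabla a|^2\big).
\]
When we differentiate $\int a^n$ using Lemma \ref{evo}, the term $n^2|h|^2a^{n-2}a_1^2$ is dominated by the term $-n^2|h|^2a^n$ coming from the volume form. With \eqref{N} we get
\begin{equation}\label{dE}
\frac1n\frac d{dt}\int_{M_t}a^n\le-D+\frac32I .
\end{equation}
Multiply \eqref{simons} by $a^{n-2}$, integrate by parts, and use $\int a^{n-2}\Delta a^2\le0$ and \eqref{cod}. This gives
\begin{align*}
n\int(k^2a^n&-ka^{n+1})-\frac32I\\
&\le\int a^{n-2}\Big(\frac{n-1}n|\nabla H|^2-|\nabla\Ao|^2+(n-2)|\nabla a||\nabla H|\Big)\\
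&\le n\int a^{n-2}\Big(\frac12|\nabla\Ao|^2+\sqrt{n-2}\,|\nabla a||\nabla\Ao|\Big)\le nD .
\end{align*}
Since $ka^{n+1}\le\frac12(k^2a^n+a^{n+2})$, it follows that $\int k^2a^n\le2D+\frac52I$. By Kato's inequality,
\[
\Big(1+\frac1n\Big)^2\int a^{n-2}|\nabla a|^2\le\frac{(1+1/n)^2}{n-1}D\le\frac94D .
\]
Now \eqref{sob1} with $\psi=a$ yields
\[
2\pi e\,I\le n\|a\|_n^2\Big(\frac{17}4D+\frac52I\Big).
\]
As long as $n\|a\|_n^2\le\frac32$, this implies $D\ge2I$, and then \eqref{dE} gives $\frac d{dt}\int a^n\le-\frac n2I$. Initially $n\|a\|_n^2\le1$, so the last inequality holds on all of $[0,T)$. Thus $\|a\|_n$ is nonincreasing and $\int_0^TI\,dt<\infty$. Apply Theorem \ref{crit} with $\theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We will take $C_0\ge12$. For $n\le C_0$ the hypothesis is empty or forces $\Ao=0$, so assume $n>C_0$. Put
\[
\varepsilon=\frac{C_0}n\in(0,1),\qquad\theta=\frac n{n-1+\varepsilon}\in(1,\theta_n),\qquad u=a^2,\qquad v=\theta k^2,
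\]
and define
\[
\Psi=u+nt(u^2-v^2),\qquad\psi=\Psi_+^{1/2},\qquad E(t)=\int_{M_t}\psi^n .
\]
Note that $E(0)=\int_M|\Ao|^n$. We will show that $E$ is nonincreasing. Write $\tau=2nt$ and
\[
\varphi=\Psi-v=(u-v)\big(1+nt(u+v)\big).
\]
Thus $u$ lies between $v$ and $\Psi$. In particular $|u-v|\le|\varphi|$ and $|\Psi-u|\le|\varphi|$.

\textbf{Step 1.} We show that on the set $\{\Psi>0\}$,
\begin{equation}\label{X}
X:=\Box\Psi-2n|h|^2\Psi\le n\varphi^2+2nv\varphi+2\Psi^2+26|\varphi|(\Psi+|\varphi|).
\end{equation}
On this set $u>0$. Also $\tau^2v^2\le\tau^2u^2+2\tau u$, so $\tau v\le1+\tau u$. By Lemma \ref{evo},
\[
\Box u=-2|\nabla\Ao|^2+2uP,\qquad\Box v=-2\theta|\nabla h|^2+2vQ,
\]
where
\[
P=\frac{N+n|h|^2a_1^2}u-nc,\qquad Q=n|h|^2+q,\qquad q=\frac{a_1^2|h|^2}{k^2}\in[0,u],
\]
and $q=0$ if $k=0$. We compute
\[
\Box\Psi=n(u^2-v^2)+(1+\tau u)\Box u-\tau v\Box v-\tau|\nabla u|^2+\tau|\nabla v|^2 .
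\]
We have $|\nabla v|^2\le4\theta v|\nabla h|^2$ and, by \eqref{cod}, $|\nabla h|^2\le\frac1n|\nabla\Ao|^2$. So the gradient terms in $\Box\Psi$ add up to at most
\[
-2(1+\tau u)|\nabla\Ao|^2+6\theta\tau v|\nabla h|^2\le0 .
\]
Using $u+\tau(u^2-v^2)=2\Psi-u$ and $|h|^2=k^2-c$, we obtain
\begin{equation}\label{X1}
X\le n(u^2-v^2)+2nk^2(\Psi-u)+2q(2\Psi-u)+Y,
\end{equation}
where
\[
Y=2nc(u-\Psi)+2(1+\tau u)u(P-Q).
\]

Since $nk^2=nv-(1-\varepsilon)v$, the first two terms on the right of \eqref{X1} equal
\[
n(u-v)^2+2nv\varphi-2(1-\varepsilon)v(\Psi-u)\le n\varphi^2+2nv\varphi+2v|\varphi| .
\]
The third is at most $2u(2\Psi-u)_+\le2\Psi^2$. To bound $Y$ we distinguish two cases.

If $u\le4k^2$, the second inequality in \eqref{N} and $n\ge12$ give
\[
P-Q\le\frac{a_1^2}u\cdot\frac{cu}{k^2}+\frac{a_2^2}u\big(3u-n|h|^2\big)-nc\le(12-n)c\le0 .
\]
Hence $Y\le24cu-2nc\Psi\le24c(u-\Psi)\le24v|\varphi|$.

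If $u>4k^2$, then $u>2v$. Therefore $\Psi\ge u$, $\varphi\ge\frac12\Psi$ and $\Psi\ge\frac38(1+\tau u)u$. The first inequality in \eqref{N} gives $P-Q\le\frac32u$. Hence $Y\le8\Psi u\le16\Psi\varphi$.

As $v\le\Psi+|\varphi|$, this proves \eqref{X}.

\textbf{Step 2.} We show that, for a suitable $C_0$,
\begin{equation}\label{mono}
E(t)\le e^{-\varepsilon}\sigma_n\quad\Longrightarrow\quad E'(t)\le-\frac{n\varepsilon}2\int_{M_t}\psi^{n+2}.
\end{equation}
This is clear if $E(t)=0$, so assume $E(t)>0$. Below, $C_1,C_2$ and the implied constants are absolute and independent of $C_0$. Integration by parts gives
\begin{equation}\label{dE2}
\frac1nE'=-(n-2)\int\psi^{n-2}|\nabla\psi|^2+\frac12\int\psi^{n-2}X .
\end{equation}
We multiply \eqref{sob2} by $(n-2)(1+\frac1n)^{-2}=n+O(1)$, and use $\log(\sigma_n/E)\ge\varepsilon$, $\ell^2=n+O(1)$ and
\[
\Psi-k^2=\varphi+\frac{1-\varepsilon}n(\Psi-\varphi).
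\]
The result is
\[
(n-2)\int\psi^{n-2}|\nabla\psi|^2\ge\int\psi^{n-2}\Big[n\Psi\varphi+(1+\varepsilon)\Psi^2-C_1\Big(|\varphi|\Psi+\frac{\Psi^2}n\Big)\Big].
\]
Insert this and \eqref{X} into \eqref{dE2}. Since $nv\varphi-n\Psi\varphi=-n\varphi^2$, we find
\begin{align*}
\frac1nE'&\le\int\psi^{n-2}\Big[-\frac n2\varphi^2-\varepsilon\Psi^2+C_2\Big(\varphi^2+|\varphi|\Psi+\frac{\Psi^2}n\Big)\Big]\\
&\le\int\psi^{n-2}\Big[-\Big(\frac n4-C_2\Big)\varphi^2-\Big(\varepsilon-\frac{C_2+C_2^2}n\Big)\Psi^2\Big].
\end{align*}
So \eqref{mono} holds with $C_0=\max\{12,\,4(C_2+C_2^2)\}$.

\textbf{Step 3.} By hypothesis $E(0)\le(1-\varepsilon)\sigma_n<e^{-\varepsilon}\sigma_n$. It follows from \eqref{mono} that $E$ is nonincreasing on $[0,T)$ and that $\int_0^T\int\psi^{n+2}<\infty$. Where $u\ge v$ we have $\Psi\ge u$, so $\psi^2\ge(a^2-\theta k^2)_+$ everywhere. Theorem \ref{crit} completes the proof.
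\end{proof}

\section{The sharpness of the convergence theorems}

\begin{proof}[Proof of Theorem \ref{C}]
Fix $\varepsilon\in(0,1)$. It suffices to construct, for large $n$, an example with $\int|\Ao|^n\le(e^\varepsilon+o(1))\sigma_n$. Implied constants may depend on $\varepsilon$ but not on $n$. Until Step 4 we take $c=0$ and use coordinates $(x,y)\in\R\times\R^n$.

\textbf{Step 1. The initial hypersurface.} Let $\lambda=1+\frac{1+2\varepsilon}{2n}$. Let $W(x,t)$ be the solution of $W_t=W_{xx}$ which is even in $x$ and satisfies $W(0,0)=\frac12$ and
\[
1+W_{xx}=\frac\lambda{\sqrt{1+2t}}\exp\Big(-\frac{x^2}{2(1+2t)}\Big).
\]
Put $w=W(\cdot,0)$. On $x>0$ the function $w'=-x+\lambda\int_0^xe^{-s^2/2}ds$ is concave, positive near $0$, and tends to $-\infty$. So $w$ has exactly one positive zero, which is simple, and
\[
M_0=\{|y|^2=2w(x)\}
\]
is a smoothly embedded sphere.

Write $r=\sqrt{2w}$ and $L=\sqrt{2w+w'^2}\ge r$. The two principal curvatures of $M_0$ differ by $r^2(1+w'')L^{-3}$, and the volume element is $\sigma_{n-1}r^{n-2}L\,dx$. Hence
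\[
\int_{M_0}|\Ao|^n\le\Big(\frac{n-1}n\Big)^{\frac n2}\sigma_{n-1}\lambda^n\int_{\{w>0\}}e^{-nx^2/2}\,\frac{dx}L .
\]
We have $(L^2)'=2w'(1+w'')$, and $w'\ge-x^3/6$ for $x\ge0$. It follows that $L^2\ge\max\{1-\frac{2\lambda}3,1-\frac{\lambda x^4}{12}\}$, so $L^{-1}\le1+O(x^4)$. Since $\sigma_{n-1}\sqrt{2\pi/n}=(1+o(1))\sigma_n$, we obtain $\int_{M_0}|\Ao|^n\le(e^\varepsilon+o(1))\sigma_n$.

\textbf{Step 2. The neck closes.} For a function $U(x,t)$ put
\[
\phi_U=\tfrac12|y|^2+(n-1)t-U(x,t).
\]
If $\nu_1$ is the $x$-component of the unit normal of $M_t$, then along the flow
\begin{equation}\label{bar}
\Box\phi_U=U_{xx}-U_t-\nu_1^2(1+U_{xx}).
\end{equation}
Thus $\Box\phi_W\le0$, and $\phi_W\le0$ on $M_t$ by the maximum principle. So $M_t$ misses the hyperplane $\{x=0\}$ whenever $m(t):=W(0,t)-(n-1)t$ is negative.

For $0\le t\le1/n$ we have
\begin{equation}\label{exp}
W_{xx}=\frac{1+2\varepsilon}{2n}-t-\frac{x^2}2+O(n^{-2}+x^4),
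\end{equation}
and so $m'=-(n-1)+O(1/n)$. Let $\delta=\varepsilon^2/4$, and define $t_1<t_*<1/n$ by $m(t_1)=\delta/n$ and $m(t_*)=0$. Then
\begin{equation}\label{times}
t_1=\frac1{2n}+O(n^{-2}),\qquad t_*-t_1=\frac\delta{n^2}+\frac{\varepsilon^2}{4n^3}+O(n^{-4}).
\end{equation}

\textbf{Step 3. The two ends survive.} Put
\[
\mu^2=\frac{16n}\delta,\qquad Z=n^{-5/2}e^{2\mu^2t}\cosh\mu x,\qquad U=W-Z .
\]
We claim that $\phi_U>0$ on $M_t$ for $t\le t_1$, as long as the flow exists. This is true at $t=0$. At a first zero of $\phi_U$ we have $\Box\phi_U\le0$, and the vector $(-U_x,y)$ is normal to $M_t$. Since $U_{xx}-U_t=\mu^2Z$ and $1+U_{xx}\le2$, \eqref{bar} gives
\[
\mu^2Z\le2\nu_1^2\le2 .
\]
Hence $Z\le\delta/(8n)$, and so $|x|\le n^{-1/2}\log n$. For such $x$, \eqref{exp} yields $W_x=O(n^{-3/2}\log^3n)$ and $W(x,t)-W(0,t)=o(1/n)$. Therefore
\[
|y|^2=2\big(m(t)-Z+o(1/n)\big)\ge\delta/n .
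\]
Using $|Z_x|\le\mu Z$ and $\mu^2Z\ge n^{-3/2}$, we get
\[
2\nu_1^2\le\frac{2U_x^2}{|y|^2}\le\frac{4n}\delta\big(W_x^2+\mu^2Z^2\big)\le O(n^{-2}\log^6n)+\frac12\mu^2Z<\mu^2Z .
\]
This contradiction proves the claim.

Let $x_1=\sqrt{\varepsilon/n}$ and $p_\pm=(\pm x_1,0)$. For $|x|\le2n^{-1/2}$ and $t\le t_1$ we have $Z=O(n^{-5/2})$ and $U_x=O(n^{-3/2})$. In particular $\phi_U(p_\pm,t)=-m(t)+O(n^{-2})<0$. Thus $M_t$ never meets $p_\pm$ for $t\le t_1$, and continues to enclose both points. By \eqref{exp} and \eqref{times},
\[
U(x_1,t_1)-(n-1)t_1=\frac\delta n+\frac{11\varepsilon^2}{24n^2}+O(n^{-5/2}).
\]
Define $R$ by $\frac12R^2=\frac\delta n+\frac{\varepsilon^2}{3n^2}$, so that $R\le n^{-1/2}$. On the closed ball of radius $R$ about $p_+$,
\[
\phi_U(\cdot,t_1)\le-\frac{\varepsilon^2}{8n^2}+O(n^{-5/2})-\frac12(x-x_1)^2+O(n^{-3/2})|x-x_1|<0 .
\]
By symmetry the same holds about $p_-$. So if $T>t_1$, then $M_{t_1}$ encloses both balls. Under the flow their boundaries survive for a time $R^2/(2n)$, which exceeds $t_*-t_1$ by \eqref{times}.

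By the avoidance principle, $M_t$ encloses $p_+$ and $p_-$ for all $t<\min\{T,t_1+R^2/(2n)\}$. Being connected, it then meets $\{x=0\}$. Step 2 now forces $T\le t_*$. Since $M_t$ encloses $p_\pm$ for all $t<T$, it does not shrink to a point.

\textbf{Step 4. The case $c>0$.} Fix $n$ as above. By scaling it suffices to treat one small value of $c$. Consider the same $M_0$ in the metric $(1+\frac c4(x^2+|y|^2))^{-2}g_{\mathrm{Euc}}$ of curvature $c$. By conformal invariance $\int|\Ao|^n$ is unchanged. Comparison with a geodesic sphere keeps the flow in a fixed compact set. There $\Box$, applied to $\phi_W$, $\phi_U$ or the squared Euclidean distance to $p_\pm$, changes by $O(c)$. So $\phi_W\le O(c)$ for $t\le1/n$, and the strict inequalities of Step 3 persist for small $c$. The conclusion follows as before.
\end{proof}

\begin{prop}\label{hyp}
For every $n\ge2$, the hyperbolic space $\F^{n+1}(-1)$ contains embedded $n$-spheres with arbitrarily small $\|\Ao\|_n$ whose flow becomes singular in finite time without shrinking to a point.
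\end{prop}

\begin{proof}
We use the model $\{-X_0^2+X_1^2+|Y|^2=-1,\ X_0>0\}$ with $Y\in\R^n$. Along the flow each coordinate satisfies $\Box X=-nX$. On the tangent directions with $dX_1=0$, the map $dY$ does not decrease length, so $|\nabla Y|^2\ge n-1$. It follows that
\[
\phi=e^{2nt}\big(|Y|^2+\tfrac12\big)-\eta e^{nt}X_0
\]
satisfies $\Box\phi\le0$ for every constant $\eta$.

For large $\eta$, let $M_0$ be the radial graph
\[
(X_1,Y)=\sqrt{X_0^2-1}\;(\omega_1,\omega'),\qquad X_0=\frac\eta{|\omega'|^2+10^{-2}},\qquad(\omega_1,\omega')\in S^n .
\]
In the Poincar\'e ball, $M_0$ converges smoothly to the unit sphere as $\eta\to\infty$. By conformal invariance $\|\Ao\|_n\to0$. On $M_0$ we have $|Y|^2\le\eta X_0-10^{-2}X_0^2$, so $\phi\le0$ initially, and hence for all $t$. Where $X_1=0$ we have $|Y|^2+\frac12\ge\frac12X_0^2$. Thus $M_t$ misses $\{X_1=0\}$ once $e^{nt}>2\eta$.

Now consider the geodesic balls $\{\sqrt{65}X_0\mp8X_1\le3\eta\}$, centered at $(\sqrt{65},\pm8,0)$. Since $\sqrt{65}-8|\omega_1|\ge4(|\omega'|^2+10^{-2})$, both are enclosed by $M_0$. Their boundaries survive until $e^{nt}=3\eta$. As in the previous proof, $e^{nT}\le2\eta$ and $M_t$ encloses both centers for all $t<T$.
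\end{proof}

\section{Open Problems}

We have shown that $(1-C_0/n)\sigma_n\le\mathcal E(n,d,c)\le(1+o(1))\sigma_n$ for $c\ge0$. The following questions remain.

\begin{problem}
Find $\mathcal E(n,d,c)$ for fixed $n$. Does it depend on $d$ or on $c\ge0$? Does $n(\mathcal E(n,d,c)/\sigma_n-1)$ converge as $n\to\infty$?
\end{problem}

The examples of Theorem \ref{C} are standard spheres, so they say nothing about the best constant in the sphere theorem.

\begin{problem}
Find the largest $\mathcal E'(n)$ such that every closed submanifold of a Euclidean space with $\int_M|\Ao|^n<\mathcal E'(n)$ is diffeomorphic to the standard $n$-sphere.
\end{problem}

\end{document}
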